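\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\B{\mathbb{B}}
\def\Af{\mathbb{A}_f}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\fp{\mathfrak{p}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\Gal{\mathrm{Gal}}
\def\SU{\mathrm{SU}}
\def\SL{\mathrm{SL}}
\def\rank{\mathrm{rank}\,}
\def\diag{\mathrm{diag}}

\title{Quadratic growth of rational points in the Mordell--Weil rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Fermat quintic and the genus two curve $y^2=x^5+1$ have
$\gg d^2$ rational points over certain number fields of arbitrarily large
degree $d$, over which their Jacobians have rank $\ll d$. The points are
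images of CM points on a Picard modular surface. It follows that the bound in
the uniform Mordell--Lang theorem for curves cannot be linear in the rank,
which answers a question of Stoll.
\end{abstract}

In 1986 Mazur \cite{mazur} asked whether the number of points of a curve that
lie in a subgroup of its Jacobian can be bounded in terms of the genus of the
curve and the rank of the subgroup. Let $Y$ be a smooth projective complex
curve of genus $g\geq 2$, embedded in its Jacobian $J$ by the choice of a base
point, and let $\Lambda\subset J(\C)$ be a subgroup of rank at most $r$. Put
$$N(g,r)=\sup_{Y,\Lambda}\ \#(Y(\C)\cap\Lambda),$$
the base point being allowed to vary as well. This quantity bounds $\#Y(K)$
whenever $Y$ is defined over a number field $K$ and $J(K)$ has rank $r$.
Dimitrov, Gao and Habegger \cite{dgh} and K\"uhne \cite{kuhne}, building on
Vojta's method, proved that it is finite and at most exponential in $r$. Yu,
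Yuan and Zhou \cite{yyz} have since obtained the explicit bound
$$N(g,r)\leq 10^{13}g^8
\min\left\{1+\frac{5}{4\sqrt g},\ 1+\frac{3\log g}{g}\right\}^{r}.$$

Much less has been known in the other direction. The Weierstrass points of a
hyperelliptic curve, together with $r$ pairs of opposite points, give
$N(g,r)\geq 2g+2+2r$. We know of no earlier lower bound, for any fixed genus,
that grows faster than linearly in $r$. For the equation $x+y=1$ in a torus,
Erd\H{o}s, Stewart and Tijdeman \cite{est} found far more solutions by counting
integers with small prime factors, but their argument does not apply to
projective curves.

There were also reasons to think that linear growth might be the truth.
Chabauty's method gives bounds of this shape in the range where it applies.
For instance, Stoll \cite{stoll} showed that a hyperelliptic curve over $\Q$ of
rank $r\leq g-3$ has at most $8rg+33(g-1)+1$ rational points. He observed too
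that, in the dimension count behind the Zilber--Pink conjecture, $2r+5$ points
in a group of rank $r$ already reach the threshold of an unlikely
intersection. At the end of section 2 of \cite{stoll} he asks whether
$\#Y(K)\ll_{[K:\Q]}g+r$, and whether one even has
\begin{equation}\label{question}
N(g,r)\ll g+r.
\end{equation}
We prove that (\ref{question}) is false. It fails already for one fixed curve
of genus two, with $\Lambda$ the full Mordell--Weil group over a number field.

\begin{thm}
Let $Y$ be the smooth projective model of one of the curves
$$u^5+w^5=1,\qquad y^2=x^5+1,$$
let $J$ be its Jacobian, and let $p\equiv 1 \pmod 5$ be a prime. There are a
number field $K$, a $\Z_p$-extension of $K$ with layers $K_m$, and constants
$c,C>0$ such that for all $m\geq 0$,
$$\#Y(K_m)\geq c\,p^{2m},\qquad \rank J(K_m)\leq C\,p^m.$$
\end{thm}

\begin{cor}
For $g=2$ and $g=6$ we have $N(g,r)\gg r^2$. Moreover, for every large $d$,
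each of the two curves has $\gg d^2$ points over some number field of degree
at most $d$.
\end{cor}

The second statement bears on a different uniformity problem. By work of
Caporaso, Harris and Mazur \cite{chm} and Pacelli \cite{pacelli}, Lang's
conjecture implies a bound for $\#Y(K)$ depending only on $g$ and $[K:\Q]$.
Any such bound must be at least quadratic in the degree, already for $g=2$.

The exponent $2$ is the dimension of a Shimura variety, and it is no harder to
work in arbitrary dimension. Let $E\subset\C$ be a CM field whose maximal
totally real subfield $F$ is not $\Q$. Let $V$ be an $E$-vector space of
dimension $n+1\geq 2$ with a hermitian form $h$, linear in the first variable.
We assume that $h$ has signature $(n,1)$ at the given real place of $F$ and is
positive definite at the others. The group
$$G=\mathrm{Res}_{F/\Q}\,\SU(V,h)$$
acts on the $n$-dimensional complex ball $\B$ of negative lines in
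$V\otimes_E\C$, and its arithmetic subgroups act with compact quotient.

\begin{thm}
Let $Y$ be a smooth projective curve of genus at least two over
$\bar\Q\subset\C$, with Jacobian $J$. Suppose there is a non-constant
holomorphic map $\B\to Y(\C)$ that is invariant under a congruence subgroup of
$G(\Q)$. Then for all but finitely many primes $p$ that split completely in
$E$, there are a number field $K$ over which $Y$ is defined, a $\Z_p$-extension
of $K$ with layers $K_m$, and constants $c,C>0$ such that for all $m\geq0$,
$$\#Y(K_m)\geq c\,p^{nm},\qquad \rank J(K_m)\leq C\,p^m.$$
\end{thm}

Here is the plan. A congruence quotient $S$ of $\B$ parametrizes abelian
varieties, among them products $A_0\times A_1^n$ with $A_0$ and $A_1$ of CM
type. Because one factor is repeated, Galois acts on a rank $n+1$ summand of
the $p$-adic Tate module through a group that is one-dimensional modulo
scalars. So an extension of degree $p^m$ suffices to define about $p^{nm}$
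isogenous abelian varieties. The resulting points of $S$ are then followed
through the maps
$$S(K_m)\longrightarrow Y(K_m)\longrightarrow J(K_m).$$
The Andr\'e--Oort theorem for $S\times S$ shows that the first map loses at
most a constant factor in their number. Descent shows that the last group has
rank $O(p^m)$.

For $n=1$ this is the familiar construction of Heegner points in an
anticyclotomic tower \cite{mazuricm}, and the use of Andr\'e--Oort to control
the images of such points goes back to Cornut \cite{cornut}. For general $n$,
the points are of the kind that make up the special zero-cycles of Kudla and
Rapoport \cite{kr}. The surface needed for theorem 1 comes from one of
Hirzebruch's ball quotients \cite{hirzebruch}, whose group was determined by
Yamazaki and Yoshida \cite{yy}. What is new is the count of rational points on
the curve.

\section{Hecke translates of a CM point}

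We work in the setting of theorem 2. Choose an orthogonal basis
$e_0,\ldots,e_n$ of $V$ with $h(e_0,e_0)<0$, and let $L=\bigoplus_i\cO e_i$,
where $\cO$ is the ring of integers of $E$. For an integer $q\geq3$, let
$U\subset G(\Af)$ be the group of elements that preserve $L\otimes\hat\Z$ and
act trivially on $L/qL$, and let $\Gamma=G(\Q)\cap U$. We fix $q$ so that the
given map $\B\to Y(\C)$ is $\Gamma$-invariant. The group $\Gamma$ is
torsion-free, so it acts freely on $\B$. Thus $S=\Gamma\backslash\B$ is a
smooth projective variety, and we have a non-constant morphism
$$f:S\to Y.$$
Since $G$ is simply connected and almost $\Q$-simple, with $G(\R)$
non-compact, strong approximation (\cite{pr}, theorem 7.12) says that $G(\Q)$
is dense in $G(\Af)$.

We recall the modular interpretation of $S$. Choose $\delta\in E^\times$ with
$\bar\delta=-\delta$ such that the alternating form
$$\psi(x,y)=\mathrm{Tr}_{E/\Q}(\delta\,h(x,y))$$
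is integral on $L$. The element $j=\delta/|\delta|$ of $E\otimes\R$ has square
$-1$. A point $z\in\B$ splits $V_\R=V\otimes_\Q\R$ into the negative line $z$
and its orthogonal complement, on which $h$ is positive definite. Let $I_z$ be
the complex structure that is $-j$ on the former and $j$ on the latter. Then
$I_z$ preserves $\psi$, and $\psi(x,I_zx)>0$ for $x\neq0$. Hence
$$A_z=(V_\R,I_z)/L$$
is an abelian variety with an action of $\cO$, a polarization, and a level
structure $L/qL\simeq A_z[q]$. An isomorphism $A_z\simeq A_{z'}$ respecting
these data is a unitary automorphism of $L$ that is congruent to $1$ modulo $q$
and takes $z$ to $z'$. Its determinant is a root of unity congruent to $1$
modulo $q$, and so equals $1$. The automorphism therefore lies in $\Gamma$.

Abelian varieties with these three structures have a fine moduli scheme $\cM$
over $\Q$, and $z\mapsto A_z$ identifies $S$ with a connected component of
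$\cM_\C$. It is also a connected component of a Shimura variety for the group
of unitary similitudes of $V$ with rational multiplier (\cite{shimura};
\cite{deligne}, section 4). So $S$ has a model over a number field
$K\subset\C$ with the following property: if $A_z$ with its structures is
defined over an extension $K'$ of $K$, then the corresponding point lies in
$S(K')$. By the theorem of de Franchis there are only finitely many
non-constant morphisms $S\to Y$, so $f$ is defined over $\bar\Q$. We enlarge
$K$ so that $Y$ and $f$ are defined over it.

Let $z_0\in\B$ be the line spanned by $e_0$, and put $A=A_{z_0}$. The complex
structure $I_{z_0}$ preserves each $Ee_i\otimes\R$, and is multiplication by
$j$ on it for $i\geq1$. Thus
$$A\simeq A_0\times A_1^n,$$
where $A_0$ and $A_1$ have complex multiplication by $\cO$. In particular, $A$
is defined over $\bar\Q$, and its endomorphism ring contains
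$\cO\times M_n(\cO)$. We enlarge $K$ so that $A$, its three structures and all
of its endomorphisms are defined over $K$.

Now fix an odd prime $p\nmid q$ that splits completely in $E$ and for which
$\psi$ is perfect on $L\otimes\Z_p$. These are the primes for which we prove
theorem 2. Let $\fp$ be a prime of $E$ above $p$, and $v$ the place of $F$
below it. The Tate module of $A$ is $L\otimes\Z_p$, and we write
$$T=L_\fp=\Z_pe_0\oplus\cdots\oplus\Z_pe_n$$
for its $\fp$-component. The form $\psi$ identifies $L_{\bar\fp}$ with the dual
of $T$. The factor $\SU(V)(F_v)$ of $G(\Q_p)$ is
$\SL(V_\fp)=\SL_{n+1}(\Q_p)$, acting on $V_{\bar\fp}$ by the contragredient.

The action of $G_K=\Gal(\bar\Q/K)$ on $T$ commutes with
$\Z_p\times M_n(\Z_p)$. It therefore has the form
$$\diag(\chi_0,\chi_1,\ldots,\chi_1)$$
for two characters $\chi_0,\chi_1:G_K\to\Z_p^\times$. Put $\chi=\chi_0/\chi_1$,
and enlarge $K$ one last time so that $\chi$ takes values in $1+p\Z_p$. The
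group $\chi(G_K)$ is then trivial or isomorphic to $\Z_p$. Let $K_m$ be the
fixed field of $\chi^{-1}(\chi(G_K)^{p^m})$. Then
\begin{equation}\label{chi}
\chi(\sigma)\equiv1\pmod{p^m}\qquad\mbox{for all }\sigma\in G_{K_m}.
\end{equation}
We will see in the next section that $\chi$ is non-trivial, so that the $K_m$
are the layers of a $\Z_p$-extension.

For the rest of this section, let $m=(n+1)k$ with $k\geq1$. Let $P_m$ be the
set of vectors $a=(a_1,\ldots,a_n)\in(\Z/p^m)^n$ that are non-zero modulo $p$,
so that
$$\#P_m=(1-p^{-n})\,p^{nm}.$$
For $a\in P_m$, lift the $a_i$ to integers and define
$$T_a=p^k\left(T+\Z_p\,\frac{e_0+a_1e_1+\cdots+a_ne_n}{p^m}\right)
\subset V_\fp.$$
Different vectors $a$ give different lattices. We have $T_a=g_aT$, where
$$g_ae_0=p^{-nk}(e_0+a_1e_1+\cdots+a_ne_n),\qquad
g_ae_i=p^ke_i\quad(i\geq1).$$
The determinant of $g_a$ is $1$, so we may regard $g_a$ as an element of
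$G(\Af)$ that is trivial away from $v$. By strong approximation, choose
$\gamma_a\in G(\Q)\cap g_aU$. The lattice $L_a=\gamma_aL$ has $\fp$-component
$T_a$, has the dual of $T_a$ as its $\bar\fp$-component, and agrees with $L$ at
all other primes. The points we are interested in are
$$s_a=\Gamma\gamma_a^{-1}z_0\in S.$$

\begin{lem}
For every $a\in P_m$, the point $s_a$ lies in $S(K_m)$.
\end{lem}

{\em Proof.} The map $\gamma_a$ identifies $A_{\gamma_a^{-1}z_0}$ with
$$A'=(V_\R,I_{z_0})/L_a.$$
It is $E$-linear, preserves $\psi$, and is congruent to $1$ modulo $q$. So the
$\cO$-action, polarization and level structure of $A'$ are obtained from those
of $A$ through the $p$-power quasi-isogeny $\phi:A\to A'$ induced by the
identity of $V_\R$. It is enough to show that $A'$ and $\phi$ are defined over
$K_m$.

An element $\sigma\in G_{K_m}$ acts on $V_\fp$ as a unit scalar times
$\diag(\chi(\sigma),1,\ldots,1)$. The latter matrix preserves $T$, and it
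changes $p^{-m}(e_0+\sum a_ie_i)$ by $p^{-m}(\chi(\sigma)-1)e_0$, which lies in
$T$ by (\ref{chi}). Hence $\sigma$ preserves $T_a$. Since $\psi$ gives the Weil
pairing, $\sigma$ multiplies it by an element of $\Z_p^\times$, and so $\sigma$
preserves the dual of $T_a$ as well. Thus $L_a\otimes\Z_p$ is stable under
$G_{K_m}$.

Now $L_a\supset p^mL$, and we have shown that the finite $p$-subgroup
$p^{-m}L_a/L$ of $A$ is defined over $K_m$. The quotient of $A$ by this
subgroup is identified with $A'$ by multiplication by $p^m$ on $V_\R$. Under
this identification, the quotient map is $p^m\phi$. $\Box$

\begin{lem}
The points $s_a$, for $a\in P_m$, are distinct.
\end{lem}

{\em Proof.} Suppose $\gamma_b^{-1}z_0=\gamma\gamma_a^{-1}z_0$ with
$\gamma\in\Gamma$, and put $\theta=\gamma_b\gamma\gamma_a^{-1}\in G(\Q)$. Then
$\theta$ fixes $z_0$, so it preserves $Ee_0$ and its orthogonal complement
$W=Ee_1\oplus\cdots\oplus Ee_n$. Also $\theta T_a=T_b$.

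Consider a vector $t+\beta p^{-m}(e_0+\sum a_ie_i)$ with $t\in T$ and
$\beta\in\Z_p$. If it lies in $W_\fp$, then its $e_0$-coordinate shows that
$p^m$ divides $\beta$. If it lies in $\Q_pe_0$, the same holds because some
$a_i$ is a unit. In either case the vector belongs to $T$. Therefore
$$(T_a\cap\Q_pe_0)\oplus(T_a\cap W_\fp)=p^kT,$$
and likewise for $b$. It follows that $\theta T=T$. Away from $v$, each of
$\gamma_a$, $\gamma_b$ and $\gamma$ already lies in the corresponding factor of
$U$. So $\theta\in G(\Q)\cap U=\Gamma$. As $\Gamma$ acts freely on $\B$, we get
$\theta=1$. Hence $T_a=T_b$, and $a=b$. $\Box$

\medskip

We also need to know that these points do not concentrate on a subvariety. For
this we use the equidistribution of Hecke points \cite{cou, eo}, which for our
group says the following. Let $H_k\subset G(\Q)$ be a sequence of double cosets
of $\Gamma$ with $\#(H_k/\Gamma)\to\infty$, and let $z\in\B$ be any point. Then
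the points $\Gamma\gamma^{-1}z$, for $\gamma\in H_k/\Gamma$, counted with
multiplicity, become equidistributed in $S$ for the invariant probability
measure.

\begin{lem}
Let $D\subset S$ be a proper Zariski-closed subset. Then
$$\#\{a\in P_m: s_a\in D\}=o(p^{nm})\qquad\mbox{as } m=(n+1)k\to\infty.$$
\end{lem}

{\em Proof.} Let $t=\diag(p^{-n},p,\ldots,p)\in\SL(V_\fp)$, and put
$H_k=G(\Q)\cap Ut^kU$. By strong approximation, $H_k$ is a single double coset
of $\Gamma$, and $H_k/\Gamma\simeq Ut^kU/U$. The latter set is the
$\SL(T)$-orbit of the lattice $t^kT$, which is in bijection with the set of
cyclic subgroups of order $p^m$ in $p^{-m}T/T$. Hence
$$\#(H_k/\Gamma)=p^{nm}(1+p^{-1}+\cdots+p^{-n}).$$
Each $g_a$ lies in $\SL(T)\,t^k$, so the $\gamma_a\Gamma$ are distinct elements
of $H_k/\Gamma$. Since $D$ is closed and has measure zero, the proportion of
$\gamma\in H_k/\Gamma$ with $\Gamma\gamma^{-1}z_0\in D$ tends to zero. $\Box$

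\section{Passage to the curve}

The bound on the rank is a standard descent, which we include for
completeness.

\begin{lem}
Let $J$ be an abelian variety over a number field $K$, and let $K_m$ be the
layers of a $\Z_p$-extension of $K$. Then $\rank J(K_m)\leq Cp^m$ for a
constant $C$ independent of $m$.
\end{lem}

{\em Proof.} Let $\Pi$ be the Galois group of the maximal extension of $K$
unramified outside $p$, the infinite places, and the places of bad reduction
of $J$. The field $K_m$ corresponds to an open normal subgroup
$\Pi_m\subset\Pi$. Kummer theory and Shapiro's lemma give
$$J(K_m)/pJ(K_m)\hookrightarrow H^1(\Pi_m,J[p])
\simeq H^1(\Pi,J[p]\otimes\F_p[\Pi/\Pi_m]).$$
Since $\Pi/\Pi_m$ is a $p$-group, $\F_p[\Pi/\Pi_m]$ is a successive extension
of $p^m$ trivial modules. So the group on the right has dimension at most
$p^m\dim H^1(\Pi,J[p])$, and $H^1(\Pi,J[p])$ is finite by the
Hermite--Minkowski theorem. $\Box$

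\medskip

{\em Proof of theorem 2.} Let $\cH\subset S$ be the image of the orbit
$G(\Q)z_0$. It contains all the points $s_a$. The fibres of $f$ have dimension
$n-1$, so we have to rule out that many of these points share a fibre.

\begin{lem}
There are a proper Zariski-closed subset $D\subset S$ and an integer $M$ such
that every fibre of $f$ contains at most $M$ points of $\cH\setminus D$.
\end{lem}

Granting this, lemmas 1, 2 and 3 give
$$\#Y(K_m)\geq\frac1M\,\#\{a\in P_m:s_a\notin D\}
=\frac{1-p^{-n}-o(1)}{M}\,p^{nm}$$
as $m\to\infty$ through multiples of $n+1$. The fields $K_m$ increase with $m$,
and $Y(K)$ contains the image of $z_0$. So, for a suitable $c>0$, we have
$\#Y(K_m)\geq cp^{nm}$ for all $m\geq0$. If $\chi$ were trivial, every $K_m$
would equal $K$ and $Y(K)$ would be infinite, contrary to Faltings' theorem
\cite{faltings}. Thus the $K_m$ are the layers of a $\Z_p$-extension, and
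lemma 4 bounds the rank. It remains to prove lemma 5.

\medskip

{\em Proof of lemma.} Let $Z\subset S\times S$ be the Zariski closure of
$$\{(s,s')\in\cH\times\cH: f(s)=f(s')\}.$$
The equation $f(s)=f(s')$ holds on all of $Z$. We use the unconditional case of
the theorem of Klingler and Yafaev (\cite{ky}, theorem 1.2.1, case (2)): if the
Mumford--Tate groups of a set of special points of a Shimura variety lie in a
single $\mathrm{GL}_d(\Q)$-conjugacy class, for some faithful $d$-dimensional
representation, then every irreducible component of the Zariski closure of that
set is special. The point $(z_0,z_0)$ is special because $A$ has complex
multiplication. All points of $\cH\times\cH$ come from its translates under
$G(\Q)\times G(\Q)$, so the hypothesis holds.

Hence each irreducible component $Z'$ of $Z$ is special. In particular, it is
the image of an orbit
$$\Omega=H(\R)^+\cdot(z,z')\subset\B\times\B,$$
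where $H\subset G\times G$ is a connected semisimple subgroup whose real Lie
algebra is stable under the Cartan involution at $(z,z')$. Put
$\fg=\mathfrak{su}(n,1)$, and let $\fh\subset\fg\oplus\fg$ be the image of this
Lie algebra under projection to the non-compact factors. It is semisimple and
stable under the Cartan involution, and its $(-1)$-eigenspace is the tangent
space to $\Omega$ at $(z,z')$.

We claim that if $Z'$ dominates the first factor $S$, then $\dim Z'=n$. In this
case the first projection $\Omega\to\B$ is submersive somewhere, and hence
everywhere by homogeneity. So the first projection of $\fh$ contains the
$(-1)$-eigenspace of $\fg$. This eigenspace generates $\fg$, so
$\mathrm{pr}_1:\fh\to\fg$ is surjective. Write
$$\fh=\fh_1\oplus\fh_2$$
as a sum of ideals, where $\fh_2$ is the kernel of $\mathrm{pr}_1$ and
$\fh_1\simeq\fg$.

Suppose $\fh_2\neq0$. As $\fg$ is simple, $\mathrm{pr}_2(\fh_1)$ is either zero
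or all of $\fg$. It commutes with $\mathrm{pr}_2(\fh_2)\neq0$, so it must be
zero. Then $\fh\supset\fg\oplus0$, and $\Omega$ contains $\B\times\{z'\}$. This
forces $f$ to be constant, a contradiction. Therefore $\fh_2=0$, the tangent
space of $\Omega$ maps isomorphically to that of $\B$, and the claim follows.

Thus every component of $Z$ is either generically finite over the first factor
or fails to dominate it. So there are a proper closed subset $D\subset S$ and
an integer $M$ such that the fibres of $Z$ over $S\setminus D$ have at most $M$
points. For $s\in\cH\setminus D$, there are then at most $M$ points $s'\in\cH$
with $f(s')=f(s)$. This proves the lemma, and with it theorem 2. $\Box$

\section{The Fermat quintic}

We now take $E=\Q(\zeta)$ with $\zeta=e^{2\pi i/5}$, and put
$$\varpi=1-\zeta,\qquad \epsilon=\zeta+\zeta^{-1}=\frac{\sqrt5-1}{2}.$$
Then $\cO/\varpi=\F_5$, and $\epsilon$ is a unit with
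$\epsilon^2+\epsilon=1$. On $L=\cO^3$ consider the form
$$h(x,x)=-\epsilon\,x_0\bar x_0+x_1\bar x_1+x_2\bar x_2.$$
The other conjugate of $\epsilon$ is negative, so $h$ has signature $(2,1)$ at
one real place of $F=\Q(\sqrt5)$ and is positive definite at the other. Let
$\Delta$ be the group of unitary automorphisms of $L$ that are congruent to $1$
modulo $\varpi$, and let $\bar\Delta$ be its quotient by scalars, which acts
faithfully on $\B$.

We need the following uniformization theorem. The quotient
$\bar\Delta\backslash\B$ is the del Pezzo surface $\overline{M}_{0,5}$ of
degree five, which compactifies
$$M_{0,5}=\{(\lambda,\mu)\in\C^2:\ \lambda,\mu\neq0,1,\ \lambda\neq\mu\}$$
by ten rational curves. The map $\B\to\overline{M}_{0,5}$ is unramified over
$M_{0,5}$ and has ramification index $5$ along each of the ten curves. This is
the case $(\frac25,\frac25,\frac25,\frac25,\frac25)$ of Deligne and Mostow
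\cite{dm}. The identification of the monodromy group with $\Delta$ is due to
Yamazaki and Yoshida \cite{yy}; see also \cite{koike}, section 3.

The next proposition is close to results of \cite{yy} and \cite{koike}, where
the commutator subgroup of $\bar\Delta$ and the related theta constants are
studied. We give a direct proof, since the congruence property is essential
for us.

\begin{prop}
There is a non-constant holomorphic map from $\B$ to the Fermat quintic that is
invariant under the principal congruence subgroup $\Gamma\subset G(\Q)$ of
level $q=5$.
\end{prop}

{\em Proof.} The functions $\lambda$ and $1-\lambda$ pull back to meromorphic
functions on $\B$ whose divisors are divisible by $5$. As $\B$ is simply
connected, there are meromorphic functions $u,w$ on $\B$ with
$$u^5=\lambda,\qquad w^5=1-\lambda.$$
The group $\bar\Delta$ multiplies each of $u$ and $w$ by a character. So both
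are invariant under the commutator subgroup $[\bar\Delta,\bar\Delta]$.

We bound the index of this subgroup. The preimage of $M_{0,5}$ in $\B$ is a
connected Galois covering with group $\bar\Delta$. Thus $\bar\Delta$ is a
quotient of $\pi_1(M_{0,5})$ in which the loops around the boundary curves have
order $5$. The group $H_1(M_{0,5},\Z)$ is generated by loops around the five
lines removed from $\C^2$. Hence $[\bar\Delta,\bar\Delta]$ has index at most
$5^5$.

Next consider the homomorphism to an additive group
$$\rho:\bar\Delta\to\mathrm{End}(L/\varpi L)/\F_5\cdot\mathrm{Id},\qquad
\gamma\mapsto\frac{\gamma-1}{\varpi}\bmod\varpi.$$
If $y\in L$ and $h(y,y)$ is a unit, the complex reflection
$$r_y(x)=x-\varpi\,\frac{h(x,y)}{h(y,y)}\,y$$
multiplies $y$ by $\zeta$ and fixes $y^\perp$, so it belongs to $\Delta$. The
form $h$ reduces to a non-degenerate symmetric bilinear form on
$L/\varpi L=\F_5^3$, which identifies $\mathrm{End}(\F_5^3)$ with
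$\F_5^3\otimes\F_5^3$. Under this identification, $(r_y-1)/\varpi$ reduces to a
non-zero multiple of $y\otimes y$. The six vectors
$$e_0,\quad e_1,\quad e_2,\quad e_0+e_1,\quad e_0+e_2,\quad
\epsilon^{-1}e_0+e_1+e_2$$
have $h(y,y)=-\epsilon,\,1,\,1,\,\epsilon^2,\,\epsilon^2,\,\epsilon^2$
respectively, and these are all units. Their tensor squares span the
six-dimensional space of symmetric tensors. So the image of $\rho$ has at least
$5^5$ elements. Comparing the two estimates, we get
$$\ker\rho=[\bar\Delta,\bar\Delta].$$

Every element of $\Gamma$ is congruent to $1$ modulo $\varpi^2$, so its image
in $\bar\Delta$ lies in $\ker\rho$. Thus $u$ and $w$ descend to rational
functions on the smooth projective surface $S=\Gamma\backslash\B$. They satisfy
$u^5+w^5=1$ and define a non-constant rational map from $S$ to the Fermat
quintic. This map is a morphism, because the target is a curve of positive
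genus. $\Box$

\medskip

{\em Proof of theorem 1.} On the Fermat quintic we have
$(u^5-w^5)^2=1-4(uw)^5$. So
$$x=-4^{1/5}uw,\qquad y=u^5-w^5$$
defines a non-constant map to the curve $y^2=x^5+1$. By proposition 1, both
curves satisfy the hypothesis of theorem 2 with $n=2$ and $q=5$. If we take
$\delta=\zeta-\zeta^{-1}$, then $\psi$ is integral on $L$ and perfect at every
prime other than $5$. Hence every prime $p\equiv1\pmod5$ satisfies the
conditions imposed in section 1. $\Box$

\medskip

{\em Proof of corollary 1.} The two curves have genus $6$ and $2$. Given a
large $r$, take the largest $m$ with $Cp^m\leq r$. Embed $Y$ using a
$K$-rational base point, and let $\Lambda=J(K_m)$. Then
$$N(g,r)\geq\#Y(K_m)\geq cp^{2m}\geq c\,(r/Cp)^2.$$
For the second statement, take the largest $m$ with $[K:\Q]\,p^m\leq d$.
$\Box$

\section{Comments I}

Galois conjugation alone cannot produce these points, since an orbit of
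$\Gal(K_m/K)$ has at most $p^m$ elements. Theorem 2 gives $\gg p^{(n-1)m}$
different orbits over the same field. This is why Heegner points of $p$-power
conductor on a Shimura curve remain consistent with (\ref{question}), and why a
surface is needed. The choice of $z_0$ matters too. If the $n+1$ factors of $A$
gave independent Galois characters, the lattices $T_a$ would become rational
only over an extension of degree about $p^{nm}$.

The result does not conflict with the Zilber--Pink conjecture. For each fixed
$r$, that conjecture confines the unlikely configurations of points to a proper
subvariety, but it says nothing about how this subvariety depends on $r$.
Theorem 1 shows that on certain curves these configurations determine the order
of growth.

\section{Comments II}

The true order of $N(g,r)$ remains open. For $g=2$ and $g=6$ it now lies
between $r^2$ and an exponential, and we do not know whether it is polynomial.
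For other genera, theorem 2 gives a superlinear bound only if some curve of
that genus is dominated by a congruence ball quotient of dimension at least
two. We have not made the constant $c$ effective, since it depends on the set
$D$ and the integer $M$ of lemma 5.

We have also not settled the first half of Stoll's question, in which the
degree of the field is fixed. Theorem 1 does restrict the form of a positive
answer. If
$$\#Y(K')\leq a(d)\,(g+\rank J(K'))$$
for all curves $Y$ of genus $g\geq2$ over all number fields $K'$ of degree at
most $d$, then taking $K'=K_m$ shows that $a(d)\gg d$.

\begin{thebibliography}{99}

\bibitem{chm} L. Caporaso, J. Harris, B. Mazur, Uniformity of rational points.
J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem{cou} L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution
of Hecke points. Invent. Math. 144 (2001), 327--351.

\bibitem{cornut} C. Cornut, Non-trivialit\'e des points de Heegner.
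C. R. Math. Acad. Sci. Paris 334 (2002), 1039--1042.

\bibitem{deligne} P. Deligne, Travaux de Shimura. S\'eminaire Bourbaki,
exp. 389, Lecture Notes in Math. 244, Springer, 1971.

\bibitem{dm} P. Deligne, G. D. Mostow, Monodromy of hypergeometric functions
and non-lattice integral monodromy. Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{dgh} V. Dimitrov, Z. Gao, P. Habegger, Uniformity in Mordell--Lang for
curves. Ann. of Math. 194 (2021), 237--298.

\bibitem{est} P. Erd\H{o}s, C. L. Stewart, R. Tijdeman, Some diophantine
equations with many solutions. Compositio Math. 66 (1988), 37--56.

\bibitem{eo} A. Eskin, H. Oh, Ergodic theoretic proof of equidistribution of
Hecke points. Ergodic Theory Dynam. Systems 26 (2006), 163--167.

\bibitem{faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern. Invent. Math. 73 (1983), 349--366.

\bibitem{hirzebruch} F. Hirzebruch, Arrangements of lines and algebraic
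surfaces. Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983,
113--140.

\bibitem{ky} B. Klingler, A. Yafaev, The Andr\'e--Oort conjecture.
Ann. of Math. 180 (2014), 867--925.

\bibitem{koike} K. Koike, On the family of pentagonal curves of genus 6 and
associated modular forms on the ball. J. Math. Soc. Japan 55 (2003);
arXiv:math/0009200.

\bibitem{kr} S. Kudla, M. Rapoport, Special cycles on unitary Shimura varieties
II: global theory. J. reine angew. Math. 697 (2014), 91--157.

\bibitem{kuhne} L. K\"uhne, Equidistribution in families of abelian varieties
and uniformity. arXiv:2101.10272.

\bibitem{mazuricm} B. Mazur, Modular curves and arithmetic. Proceedings of the
International Congress of Mathematicians (Warsaw, 1983), 185--211.

\bibitem{mazur} B. Mazur, Arithmetic on curves. Bull. Amer. Math. Soc. 14
(1986), 207--259.

\bibitem{pacelli} P. Pacelli, Uniform boundedness for rational points.
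Duke Math. J. 88 (1997), 77--102.

\bibitem{pr} V. Platonov, A. Rapinchuk, Algebraic Groups and Number Theory.
Academic Press, 1994.

\bibitem{shimura} G. Shimura, On analytic families of polarized abelian
varieties and automorphic functions. Ann. of Math. 78 (1963), 149--192.

\bibitem{stoll} M. Stoll, Uniform bounds for the number of rational points on
hyperelliptic curves of small Mordell--Weil rank. J. Eur. Math. Soc. 21 (2019),
923--956; arXiv:1307.1773.

\bibitem{yy} T. Yamazaki, M. Yoshida, On Hirzebruch's examples of surfaces with
$c_1^2=3c_2$. Math. Ann. 266 (1984), 421--431.

\bibitem{yyz} J. Yu, X. Yuan, S. Zhou, Quantitativity on the number of rational
points in the Mordell conjecture. arXiv:2602.01820.

\end{thebibliography}

\end{document}
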